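\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\title[Rigidity of Sierpi\'nski boundaries]{Quasi-isometric rigidity for Kleinian groups with Sierpi\'nski limit sets in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand\R{{\mathbb R}}
\newcommand\Z{{\mathbb Z}}
\newcommand\Sp{{\mathbb S}}
\newcommand\Hy{{\mathbb H}}
\newcommand\cB{{\mathcal B}}
\newcommand\cG{{\mathcal G}}
\DeclareMathOperator\QI{QI}
\DeclareMathOperator\QS{QS}
\DeclareMathOperator\Isom{Isom}
\DeclareMathOperator\diam{diam}
\DeclareMathOperator\dist{dist}
\DeclareMathOperator\osc{osc}
\DeclareMathOperator\capa{cap}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

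\begin{document}

\begin{abstract}
For every $n\ge2$, a convex cocompact group of isometries of $\Hy^{n+1}$ whose limit set is a Sierpi\'nski set of codimension one is shown to have finite index in its quasi-isometry group. The limit set is not assumed to be round. The same holds for every hyperbolic group whose boundary is such a set and has conformal dimension less than $n$. This gives quasi-isometric rigidity for negatively curved manifolds with totally geodesic boundary under a dimension bound, and pattern rigidity for certain Gromov--Thurston manifolds.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{S:Intro}

\noindent
A theorem of R.~Schwartz~\cite{Sc95} says that every quasi-isometry of a non-uniform lattice acting on $\Hy^{n+1}$, $n\ge2$, comes from its commensurator. For uniform lattices this fails, since every quasiconformal map of the sphere at infinity gives a quasi-isometry. Compact hyperbolic manifolds with geodesic boundary fall on the rigid side, and it is natural to ask whether this is due to their constant curvature and round limit sets, or to something more stable.

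Let $\QI(G)$ denote the group of quasi-isometries of a finitely generated group $G$, modulo bounded distance. We call $G$ \emph{rigid} if its image in $\QI(G)$ has finite index. Two groups are \emph{virtually isomorphic} if, after division by finite normal subgroups, they have isomorphic subgroups of finite index.

\begin{theorem}[R.~Frigerio~\cite{Fr06}; see also~\cite{BKM09}]\label{T:Fr}
Let $M$ be a compact hyperbolic manifold of dimension $n+1\ge3$ with non-empty totally geodesic boundary. Then $\pi_1(M)$ is rigid. Every finitely generated group quasi-isometric to $\pi_1(M)$ maps with finite kernel onto a discrete subgroup of $\Isom(\Hy^{n+1})$ commensurable with $\pi_1(M)$.
\end{theorem}

\subsection{Kleinian groups}
The limit set in Theorem~\ref{T:Fr} is the complement of a dense union of round balls. Its topological counterpart is the following. A compact set $\Lambda\subset\Sp^n$, $n\ge2$, is a \emph{Sierpi\'nski set} if it has infinitely many complementary components $D_0,D_1,\dots$, and

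\smallskip\noindent
--the union of the $D_i$ is dense, and $\diam D_i\to0$,

\noindent
--the closures $\overline{D_i}$ are pairwise disjoint,

\noindent
--each $D_i$ is the interior of $\overline{D_i}$, and $\Sp^n\setminus\overline{D_i}$ is connected.

\smallskip\noindent
The sets $C_i=\partial D_i$ are called \emph{peripheral}. The Sierpi\'nski carpet and its usual higher dimensional analogues are examples, but we do not require the $D_i$ to be balls.

For $n=2$, Thurston's hyperbolization theorem allows one to make a convex cocompact carpet limit set round, so Theorem~\ref{T:Fr} covers all such groups. It is one of the ingredients in the quasi-isometric theory of three-dimensional Kleinian groups due to P.~Ha\"issinsky~\cite{Ha15} and to P.~Ha\"issinsky and Y.~Luo~\cite{HL26}. For $n\ge3$ this reduction is impossible; see Proposition~\ref{P:Ex}. The proofs of Theorem~\ref{T:Fr}, which show that boundary maps are M\"obius transformations, then give no information. The first main result settles the problem in all dimensions.

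\begin{theorem}\label{T:Klein}
Let $n\ge2$, and let $G<\Isom(\Hy^{n+1})$ be a convex cocompact group whose limit set is homeomorphic to a Sierpi\'nski set in $\Sp^n$. Then $G$ is rigid, and every finitely generated group quasi-isometric to $G$ is virtually isomorphic to $G$.
\end{theorem}

The action on $\Hy^{n+1}$ enters only through a dimension bound; see Section~\ref{S:Prelim} for the definition of conformal dimension.

\begin{theorem}\label{T:Main}
Let $n\ge2$, and let $G$ be a hyperbolic group whose boundary is homeomorphic to a Sierpi\'nski set in $\Sp^n$ and has Ahlfors regular conformal dimension less than $n$. Then $G$ is rigid, and every finitely generated group quasi-isometric to $G$ is virtually isomorphic to $G$.
\end{theorem}

For $n=2$ this follows from~\cite{Ha15} and Theorem~\ref{T:Fr}. For $n\ge3$ it was, to our knowledge, known only for groups quasi-isometric to those of Theorem~\ref{T:Fr}.

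\subsection{Variable curvature}
J.-F.~Lafont raised the following problem, and remarked that it calls for a method different from the one used in constant curvature.

\begin{question}[{J.-F.~Lafont~\cite[Section~5]{La06}}]\label{Q:La}
Does quasi-isometric rigidity extend to negatively curved manifolds with non-empty totally geodesic boundary?
\end{question}

\begin{theorem}\label{T:Var}
Let $M$ be a compact negatively curved manifold of dimension $n+1\ge3$ with non-empty totally geodesic boundary. If $\partial\pi_1(M)$ has conformal dimension less than $n$, then the conclusions of Theorem~\ref{T:Main} hold for $\pi_1(M)$. This is the case if the sectional curvature is at most $-1$ and the volume entropy of $\widetilde M$ is less than $n$.
\end{theorem}

This is a partial answer: we do not know whether the dimension bound can be removed. The bound always holds in constant curvature. In every dimension $n+1\ge4$ it also holds for some manifolds whose groups are not quasi-isometric to those of Theorem~\ref{T:Fr}; see Section~\ref{S:Ex}.

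A related problem is that of \emph{pattern rigidity}, which goes back to R.~Schwartz~\cite{Sc97} and L.~Mosher, M.~Sageev, and K.~Whyte~\cite{MSW11}. K.~Biswas~\cite{Bi12} solved it for uniform real hyperbolic lattices. In variable curvature, under a dimension bound, M.~Mj~\cite{Mj12} treated groups of quasi-isometries with uniform constants, and patterns of filling hypersurfaces. An embedded hypersurface does not fill, and no uniformity is assumed in the next result.

\begin{theorem}\label{T:Pattern}
Let $N$ be a closed negatively curved manifold of dimension $n+1\ge3$, and let $\Sigma$ be a closed embedded totally geodesic hypersurface in $N$. Suppose that each piece $M$ obtained by cutting $N$ along $\Sigma$ satisfies the dimension bound of Theorem~\ref{T:Var}. Then $\pi_1(N)$ has finite index in the group of those elements of $\QI(\pi_1(N))$ that permute the limit spheres of the lifts of $\Sigma$.
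\end{theorem}

The main idea comes from S.~Merenkov's proof~\cite{Me21} that a quasiconformal Denjoy type map of an $n$-torus, with minimal set of measure zero, has no wandering domains of bounded geometry. On a set of measure zero, O.~Schramm's transboundary modulus~\cite{Sch95} with exponent $n$ is preserved exactly by a quasiconformal map, whatever its dilatation, and so it controls all iterates at once. For planar carpets this invariance was used earlier by M.~Bonk and S.~Merenkov~\cite{BM13}. Here we apply it to the whole group of quasisymmetries of $\partial G$.

In our setting there is no ambient quasiconformal map and no measure to be zero, so Section~\ref{S:Cap} replaces the modulus by an intrinsic capacity. Its energy is the one that D.~Ntalampekos~\cite{Nt20} uses on planar carpets, and its test functions form a variant of the Besov space of M.~Bourdon and H.~Pajot~\cite{BP03}. The device of discarding a large peripheral set is taken from M.~Bonk~\cite{Bo11}. Where~\cite{Me21} uses uniqueness of extremal distributions, we use a lower bound of topological origin and a decay estimate. Section~\ref{S:Unif} deduces that peripheral sets cannot wander and that the distortion of all quasisymmetries is uniformly bounded. Section~\ref{S:Compact} shows that the resulting compact stabilizers are finite. That argument is modeled on the proofs of Newman's theorem~\cite{Ne31,Dr69} and on the averaging used for the Hilbert--Smith problem in~\cite{RS97,Ma99,Mj12}. It does not depend on these results, nor on the recently announced proof of the Hilbert--Smith conjecture~\cite{Op26}.

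\section{Quasisymmetric maps and boundaries}\label{S:Prelim}

\noindent
Let $(X,d)$ be a compact metric space without isolated points. We write $\osc(u,E)=\sup_Eu-\inf_Eu$, and $|E|$ denotes the Lebesgue measure of a subset of a Euclidean space. The \emph{relative distance} of two continua is
$$
\Delta(E,F)=\frac{\dist(E,F)}{\min\{\diam E,\diam F\}}.
$$

Let $\eta$ and $\theta$ be homeomorphisms of $[0,\infty)$. A homeomorphism $f$ is \emph{$\eta$-quasisymmetric} if $d(a,b)\le t\,d(a,c)$ implies $d(fa,fb)\le\eta(t)\,d(fa,fc)$. The quasisymmetric self-maps of $X$ form a group $\QS(X)$. The map $f$ is \emph{$\theta$-quasi-M\"obius} if
$$
[fa,fa',fb,fb']\le\theta([a,a',b,b']),\quad\text{where}\quad
[a,a',b,b']=\frac{d(a,b)\,d(a',b')}{d(a,a')\,d(b,b')},
$$
whenever $a\ne a'$ and $b\ne b'$. Quasisymmetric maps are quasi-M\"obius. Conversely, suppose that a $\theta$-quasi-M\"obius self-map of $X$ sends three points with mutual distances at least $\sigma$ to three such points. Then it is $\eta$-quasisymmetric, with $\eta$ depending only on $\theta$ and $\sigma/\diam X$; see~\cite{Va85}.

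The space $X$ is \emph{Ahlfors $q$-regular} if it carries a measure for which balls of radius $r\le\diam X$ have mass comparable to $r^q$. In that case, for $\epsilon\le1$, an $\epsilon r$-separated subset of a ball of radius $r$ has $O(\epsilon^{-q})$ points. The (\emph{Ahlfors regular}) \emph{conformal dimension} of the boundary of a hyperbolic group is the infimum of those $q$ for which some $q$-regular metric is quasisymmetrically equivalent to a visual metric.

We use the following facts about a non-elementary hyperbolic group $G$; see~\cite{Pa96} and~\cite{Bw99}.

\smallskip\noindent
(H1) Quasi-isometries of proper geodesic hyperbolic spaces induce quasisymmetric boundary maps, and this gives an isomorphism $\QI(G)\cong\QS(\partial G)$. The isometries of a fixed such space induce $\theta$-quasi-M\"obius maps, with one $\theta$.

\smallskip\noindent
(H2) The action of $G$ on triples of distinct points of $\partial G$ is properly discontinuous and cocompact. If $g_k\to x\in\partial G$ and $g_k^{-1}\to z\in\partial G$, then the maps $g_k$ converge to $x$ locally uniformly on $\partial G\setminus\{z\}$.

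\smallskip
In Sections~\ref{S:Per}--\ref{S:Compact} the group $G$ is as in Theorem~\ref{T:Main}. We fix a $q$-regular metric $d$ on $X=\partial G$, with $q<n$, that is quasisymmetrically equivalent to a visual metric. As a topological space, $X$ is identified with a Sierpi\'nski set in $\Sp^n$, but distances in $X$ always refer to $d$. We put $Q=\QS(X)$. After dividing by the finite kernel of the action, we assume that $G\subset Q$. The elements of $G$ are $\theta$-quasi-M\"obius for one $\theta$. By (H2) there is $\sigma>0$ such that every triple of distinct points can be mapped by $G$ to a triple with mutual distances at least $\sigma$.

\section{Peripheral sets}\label{S:Per}

\noindent
The lemmas of this section are familiar for planar carpets; cf.~\cite{KK00} and~\cite{Bo11}. The first one is purely topological. We note beforehand a consequence of $\diam D_l\to0$. Let $u$ be a continuous real function on $X$. If $u$ is extended continuously to each $\overline{D_l}$, with values in the convex hull of $u(C_l)$, then the extension is continuous on $\Sp^n$. The same applies to extensions from $X\setminus C_i$ to $\Sp^n\setminus\overline{D_i}$.

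\begin{lemma}\label{L:Top}
{\rm(a)} Each $C_i$ is a continuum whose complement in $\Sp^n$ has exactly two components, and no proper closed subset of $C_i$ separates $\Sp^n$.

{\rm(b)} Every non-empty open subset of $X$ contains infinitely many peripheral sets, and $X$ is connected.

{\rm(c)} A homeomorphism between Sierpi\'nski sets in $\Sp^n$ takes peripheral sets to peripheral sets. A homeomorphism of $X$ that preserves each peripheral set is the identity.
\end{lemma}

\begin{proof}
(a) The set $C_i$ is the common boundary of the two domains $D_i$ and $V_i=\Sp^n\setminus\overline{D_i}$, and these make up its complement. So no proper closed subset of $C_i$ separates. Since $\Sp^n$ is unicoherent, $C_i=\overline{D_i}\cap\overline{V_i}$ is connected.

(b) Suppose that a spherical ball about a point of $X$ meets only finitely many $D_l$. It is then covered by their disjoint closures, and so it lies in the interior of one of them. This is impossible, because that interior is $D_l$. As $\diam D_l\to0$, the first claim follows.

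A continuous function $X\setminus C_i\to\{0,1\}$ is constant on each $C_l$, $l\ne i$. Hence it extends to a continuous function $V_i\to\{0,1\}$, and it is constant. Thus $X\setminus C_i$ is connected, and so is its closure $X$.

(c) Let $f\colon X\to X'$ be a homeomorphism. By Alexander duality, whether a compact subset separates $\Sp^n$ depends only on its homeomorphism type. So $f(C_i)$ separates. The connected set $X'\setminus f(C_i)$ lies in one component of $\Sp^n\setminus f(C_i)$. Any other component is disjoint from $X'$ and has its boundary in $X'$, so it is a complementary component $D'$ of $X'$. The set $f^{-1}(\partial D')\subset C_i$ separates $\Sp^n$, and hence equals $C_i$ by (a). The last claim follows from (b).
\end{proof}

\begin{lemma}\label{L:Five}
Let $g\in G$ and $L\ge1$. Let $x_1,x_2,x_3,y,y'$ lie in a set of diameter at most $s$, with $d(y,y')\ge s/L$ and $d(x_k,x_l)\ge s/L$ for $k\neq l$. If $s'/L\le d(gx_k,gx_l)\le s'$ for $k\ne l$, then
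$$
d(gy,gy')\ge\frac{s'}{4L^2\theta(L^2)}.
$$
\end{lemma}

\begin{proof}
An open ball of radius $s'/(2L)$ contains at most one of the points $gx_k$. So there are $k\ne l$ such that $d(gy,gx_k)$ and $d(gy',gx_l)$ are at least $s'/(2L)$. Since $[y,y',x_k,x_l]\le L^2$, the claim follows from the quasi-M\"obius inequality.
\end{proof}

\begin{lemma}\label{L:Geom}
{\rm(a)} For each $R$, the pairs $(C_i,C_j)$ with $i\ne j$ and $\Delta(C_i,C_j)\le R$ lie in finitely many $G$-orbits. Moreover, there is $\delta>0$ such that $\Delta(C_i,C_j)\ge\delta$ for all $i\ne j$.

{\rm(b)} There is $c>0$ such that each ball $B(x,r)$ with $r\le\diam X$ contains a peripheral set of diameter at least $cr$.

{\rm(c)} There is $M_0$ such that, for all $x\in X$ and $s>0$,
$$
\sum_{C_l\cap\overline B(x,s)\ne\emptyset}\min\{\diam C_l,s\}^n\le M_0s^n.
$$
In particular, $\sum_l(\diam C_l)^n<\infty$.
\end{lemma}

\begin{proof}
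(a) Let $r=\diam C_i\le\diam C_j$. By connectedness there are $x_1,x_2,x_3\in C_i$ with mutual distances at least $r/2$, and $y,y'\in C_j$ with $\dist(y,C_i)\le Rr$ and $d(y,y')=r/2$. Choose $g\in G$ so that the points $gx_k$ have mutual distances at least $\sigma$. By Lemma~\ref{L:Five}, the diameters of $gC_i$ and $gC_j$ are bounded below by a positive constant that depends only on $R$. Only finitely many peripheral sets are that large, which proves the first claim.

Take $R=1$. The finitely many pairs $(gC_i,gC_j)$ that arise have distances at least some $\delta'>0$. Let $a\in C_i$ and $b\in C_j$ be nearest points, and choose $a'\in C_i$ and $b'\in C_j$ with $d(a,a')=d(b,b')=r/2$. With $\Delta=\Delta(C_i,C_j)\le1$ we have $[a,a',b,b']\le8\Delta$, whereas $[ga,ga',gb,gb']\ge(\delta'/\diam X)^2$. So $\Delta$ is bounded below.

(b) Put $x_1=x$, and choose $x_2,x_3$ at distances $r/4$ and $r/2$ from $x$. Choose $g\in G$ for this triple as in (a). If $d(x,z)\ge r$, then $[x,z,x_2,x_3]\le3/2$, and hence
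$$
\sigma\bigl(\sigma-d(gx,gz)\bigr)\le d(gx,gx_2)\,d(gz,gx_3)\le\theta(3/2)\,d(gx,gz)\diam X.
$$
Thus $g(B(x,r))$ contains a ball $B(gx,c_1)$, with $c_1>0$ independent of $x$ and $r$. By Lemma~\ref{L:Top}(b) and compactness, this ball contains a peripheral set $C$ whose diameter is at least a fixed $c_2>0$. Lemma~\ref{L:Five}, applied to $g^{-1}$ with $s=\diam X$ and $s'=r$, gives $\diam g^{-1}C\ge cr$.

(c) By (a), the peripheral sets of diameter greater than $2^{-k-1}s$ have mutual distances at least $\delta2^{-k-1}s$. So $O(2^{kq})$ of them meet $\overline B(x,s)$. The sum is therefore $O\bigl(\sum_{k\ge0}2^{k(q-n)}s^n\bigr)$, and $q<n$.
\end{proof}

\section{Transboundary capacity}\label{S:Cap}

\noindent
For $\lambda>0$ and a continuous function $u\colon X\to\R$, let
$$
C_l^\lambda=\{x\in X\colon\dist(x,C_l)\le\lambda\diam C_l\},\qquad
\|u\|_\lambda=\Bigl(\sum_l\osc(u,C_l^\lambda)^n\Bigr)^{1/n}.
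$$
Let $\cB$ be the space of continuous $u$ with $\|u\|_\lambda<\infty$ for all $\lambda$. By Lemma~\ref{L:Geom}(c), it contains the Lipschitz functions. For $i\ne j$ define
\begin{equation}\label{E:Cap}
\capa(C_i,C_j)=\inf_{m,\,u}\ \sum_{l\ne m}\osc(u,C_l)^n,
\end{equation}
where $m$ ranges over the indices other than $i$ and $j$, and $u$ ranges over the functions in $\cB$ that equal $0$ on $C_i$ and $1$ on $C_j$. The numbers $\osc(u,C_l)$ play the role of a transboundary mass distribution. One term is omitted because a single large peripheral set can pass close to both $C_i$ and $C_j$ even when $\Delta(C_i,C_j)$ is large.

The rest of this section is devoted to the following statement.

\begin{proposition}\label{P:Cap}
Let $i\ne j$. Then

{\rm(a)} $\capa(fC_i,fC_j)=\capa(C_i,C_j)$ for every $f\in Q$;

{\rm(b)} $\capa(C_i,C_j)>0$;

{\rm(c)} if $L=\log\Delta(C_i,C_j)\ge1$, then $\capa(C_i,C_j)\le ML^{-(n-1)/2}$, where $M$ does not depend on $i$ and $j$.
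\end{proposition}

\subsection{Auxiliary lemmas}

\begin{lemma}\label{L:Inv}
If $f\in Q$ is $\eta$-quasisymmetric, then $\|u\circ f\|_\lambda\le\|u\|_{\eta(2\lambda)}$.
\end{lemma}

\begin{proof}
Let $x\in C_l^\lambda$. Take $a\in C_l$ nearest to $x$, and $b\in C_l$ with $d(a,b)\ge\frac12\diam C_l$. Then $d(fx,fa)\le\eta(2\lambda)\diam fC_l$. Thus $f(C_l^\lambda)\subset(fC_l)^{\eta(2\lambda)}$, and $f$ permutes the peripheral sets.
\end{proof}

The next lemma takes the place of the hypothesis that $X$ has measure zero.

\begin{lemma}\label{L:Null}
If the components of $\varphi\colon X\to\R^n$ belong to $\cB$, then $|\varphi(X)|=0$.
\end{lemma}

\begin{proof}
Let $\lambda=1/c$, with $c$ from Lemma~\ref{L:Geom}(b). For each small $r>0$, the sets $C_l^\lambda$ with $\diam C_l\le2r$ cover $X$. Hence
$$
|\varphi(X)|\le\sum_{\diam C_l\le2r}\ \prod_{k=1}^n\osc(\varphi_k,C_l^\lambda)
\le\sum_{k=1}^n\ \sum_{\diam C_l\le2r}\osc(\varphi_k,C_l^\lambda)^n.
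$$
The right side consists of tails of convergent series, and it tends to $0$ with $r$.
\end{proof}

\begin{lemma}\label{L:Cont}
Let $T=[0,1]\times[-1,1]^{n-1}$, and let $v\colon T\to\R^{n-1}$ be continuous with $|v(t,s)-s|\le1/4$. For each $y\in Y=(-1/2,1/2)^{n-1}$, the set $v^{-1}(y)$ contains a continuum that meets both faces $T_0=\{t=0\}$ and $T_1=\{t=1\}$.
\end{lemma}

\begin{proof}
Otherwise the compact set $v^{-1}(y)$ splits into disjoint closed sets $Z_0$ and $Z_1$, with $Z_0\cap T_1=Z_1\cap T_0=\emptyset$. Choose a continuous function $h$ on $T$ that equals $-1$ on $Z_0\cup T_0$ and $1$ on $Z_1\cup T_1$. Then $(h,v-y)$ has no zero in $T$, contrary to the Poincar\'e--Miranda theorem.
\end{proof}

\subsection{Proof of Proposition~\ref{P:Cap}}
(a) By Lemma~\ref{L:Inv}, the map $u\mapsto u\circ f$ is a bijection of $\cB$. It only permutes the numbers $\osc(u,C_l)$.

\smallskip
(b) Thicken a smooth arc from $D_i$ to $D_j$ to obtain an embedded copy of $T$ in $\Sp^n$ with $T_0\subset D_i$ and $T_1\subset D_j$. Extend the coordinate $s$ to a continuous map $\Sp^n\to\R^{n-1}$. Approximate its restriction to $X$ by a $d$-Lipschitz map, and extend the error by Tietze's theorem. This gives a continuous map $v\colon\Sp^n\to\R^{n-1}$ that is Lipschitz on $X$ and satisfies the hypothesis of Lemma~\ref{L:Cont} on $T$. Since $|v(C_l)|=O((\diam C_l)^{n-1})$, Lemma~\ref{L:Geom}(c) gives
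$$
M_T=\Bigl(\sum_l|v(C_l)|^{n/(n-1)}\Bigr)^{(n-1)/n}<\infty.
$$

Let $m$ and $u$ be as in~\eqref{E:Cap}. Extend $u$ continuously to $\Sp^n$ so that $u(\overline{D_l})=u(C_l)$ for all $l$. For $y\in Y$, let $\gamma_y$ be the continuum from Lemma~\ref{L:Cont}. Then $u(\gamma_y)\supset[0,1]$. If $\gamma_y$ meets $D_l$, then it meets $C_l$, because it is connected and is not contained in $D_l$. Thus
$$
1\le|u(X\cap v^{-1}(y))|+\sum_{l\colon y\in v(C_l\cap T)}\osc(u,C_l).
$$
By Lemma~\ref{L:Null} for $(u,v)$ and Fubini's theorem, the first term on the right vanishes for almost every $y$. We integrate over $Y_m=Y\setminus v(C_m\cap T)$ and use H\"older's inequality to get
\begin{equation}\label{E:Low}
|Y_m|\le\sum_{l\ne m}\osc(u,C_l)\,|v(C_l)|\le M_T\Bigl(\sum_{l\ne m}\osc(u,C_l)^n\Bigr)^{1/n}.
\end{equation}

For a fixed choice of $T$ and $v$ we have $|Y_m|\ge1/2$ for all but finitely many $m$. For each of the remaining $m$, choose a new $T$ inside the domain $\Sp^n\setminus\overline{D_m}$, so that $|Y_m|=1$. These finitely many instances of~\eqref{E:Low} give a positive lower bound in~\eqref{E:Cap}.

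\smallskip
(c) The capacity is symmetric, so we may assume that $r=\diam C_i\le\diam C_j$. Fix $x\in C_i$, and put $t(z)=\log d(x,z)$ and $J=[\log r,\log r+L]$. For an interval $J'=[a,b]\subset J$ of length at least $1$, let
$$
u=\min\bigl\{1,\max\{0,(t-a)/(b-a)\}\bigr\}.
$$
This function is Lipschitz, and equals $0$ on $C_i$ and $1$ on $C_j$. Since $C_l$ is connected, $t(C_l)$ is an interval, and $\osc(u,C_l)=\omega_l/|J'|$, where $\omega_l=|t(C_l)\cap J'|$.

Cover $J'$ by at most $2|J'|$ consecutive unit intervals $J_k=[a_k,a_k+1]$, and let $\omega_{lk}=|t(C_l)\cap J'\cap J_k|$. If $\omega_{lk}>0$, then $C_l$ meets $\overline B(x,e^{a_k+1})$, and
$$
\omega_{lk}\le e^{-a_k}\min\{\diam C_l,e^{a_k+1}\}.
$$
So $\sum_l\omega_{lk}^n\le e^nM_0$ by Lemma~\ref{L:Geom}(c). If $\omega_l\le W$, then at most $W+2$ of the numbers $\omega_{lk}$ are non-zero, and so $\omega_l^n\le(W+2)^{n-1}\sum_k\omega_{lk}^n$. Therefore
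\begin{equation}\label{E:Up}
\sum_{l\colon\omega_l\le W}\osc(u,C_l)^n\le2e^nM_0\Bigl(\frac{W+2}{|J'|}\Bigr)^{n-1}.
\end{equation}

If $|t(C_l)\cap J|\le\sqrt L$ for all $l$, then~\eqref{E:Up} with $J'=J$ and $W=\sqrt L$ proves the claim.

Otherwise there is $m$, necessarily different from $i$ and $j$, such that $J'=t(C_m)\cap J$ has length greater than $\sqrt L$. Let $l\ne m$, and suppose that $t(C_l)\cap J'=[a',a'+\omega_l]$ with $\omega_l>0$. Then $\dist(C_l,C_m)\le2e^{a'}$, and both sets have diameter at least $e^{a'}(e^{\omega_l}-1)$. Lemma~\ref{L:Geom}(a) gives $\omega_l\le\log(1+2/\delta)$. Now~\eqref{E:Up}, with this $J'$ and $W=\log(1+2/\delta)$, bounds the sum over all $l\ne m$, and again the claim follows.
\qed

\section{No wandering and uniform distortion}\label{S:Unif}

\noindent
Proposition~\ref{P:Cap} implies that
\begin{equation}\label{E:Bdd}
\sup_{f\in Q}\Delta(fC_i,fC_j)<\infty\quad\text{for all }i\ne j.
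\end{equation}
Indeed, the capacity is a positive constant on the $Q$-orbit of the pair, and it tends to zero as the relative distance tends to infinity. Let $K_{ij}$ be the group of those $f\in Q$ that preserve both $C_i$ and $C_j$.

\begin{lemma}\label{L:NoWand}
Every peripheral set has a finite orbit under $K_{ij}$. The maps in $K_{ij}$ send some fixed triple of points to triples whose mutual distances are bounded away from zero. The group $G\cap K_{ij}$ is finite.
\end{lemma}

\begin{proof}
Let $l\ne i,j$. By~\eqref{E:Bdd}, there is $R$ that bounds $\Delta(fC_l,C_i)$ and $\Delta(fC_l,C_j)$ for all $f\in K_{ij}$. Then
$$
0<\dist(C_i,C_j)\le(2R+1)\diam fC_l,
$$
which leaves finitely many possibilities for $fC_l$. Choose one point in each of $C_i$, $C_j$, $C_l$. Their images under $f\in K_{ij}$ lie in three distinct members of a finite family of disjoint compact sets. This proves the second claim, and the third follows from (H2).
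\end{proof}

\begin{proposition}\label{P:Unif}
The group $G$ has finitely many orbits on the $Q$-orbit of the pair $(C_0,C_1)$, and the elements of $Q$ are uniformly quasi-M\"obius. The group $K=K_{01}$ is uniformly quasisymmetric, and it is compact in the topology of uniform convergence.
\end{proposition}

\begin{proof}
Let $\mathcal V$ be the $Q$-orbit of $a=(C_0,C_1)$. By~\eqref{E:Bdd} and Lemma~\ref{L:Geom}(a), it consists of finitely many $G$-orbits. We define a graph $\cG$ with vertex set $\mathcal V$. Join $a$ to one representative of each other $G$-orbit, and to the images of $a$ under a finite generating set of $G$. Then add all $Q$-translates of these edges.

The graph $\cG$ is connected, and $Q$ acts on it by isometries, transitively on the vertices. The neighbors of $a$ form finitely many $K$-orbits, each of which is finite by Lemma~\ref{L:NoWand}. So $\cG$ is locally finite. By the same lemma the vertex stabilizers in $G$ are finite, so $G$ acts properly and cocompactly on $\cG$. The \v Svarc--Milnor lemma shows that $\cG$ is hyperbolic, and it identifies $\partial\cG$ with $X$, equivariantly and quasisymmetrically. By (H1), each $f\in Q$ induces a map $\hat f$ of $X$, and the maps $\hat f$ are uniformly quasi-M\"obius.

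We claim that $\hat f=f$. Let $x\in X$, and take $g_k\in G$ with $g_k\to x$. After passing to a subsequence, we have $f(g_ka)=h_ka'$ with $h_k\in G$ and a fixed vertex $a'$. Then $h_k\to\hat f(x)$. We may also assume that $g_k^{-1}\to z$ and $h_k^{-1}\to z'$. One of the two entries of $a$, call it $C$, does not contain $z$. Let $C'$ be the corresponding entry of $a'$. By (H2), the sets $g_kC$ shrink to $x$, and so the sets $h_kC'=f(g_kC)$ shrink to $f(x)$. But $h_k(y)\to\hat f(x)$ for $y\in C'\setminus\{z'\}$. This proves the claim.

Lemma~\ref{L:NoWand} now shows that the elements of $K$ are $\eta$-quasisymmetric for one $\eta$. Hence they and their inverses are equicontinuous. A uniform limit of them is an $\eta$-quasisymmetric homeomorphism that preserves $C_0$ and $C_1$. So $K$ is compact by the Arzel\`a--Ascoli theorem.
\end{proof}

\section{Compact groups of quasisymmetries}\label{S:Compact}

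\noindent
In this section $C_0$ may be any peripheral set. We prove the following analogue of Newman's theorem.

\begin{proposition}\label{P:Newman}
There is $\epsilon>0$, depending on $C_0$, with the following property. Let $A\subset Q$ be a compact, uniformly quasisymmetric group under which every peripheral set has a finite orbit. If $A$ preserves $C_0$ and moves each point of $C_0$ by less than $\epsilon$, then $A$ is trivial.
\end{proposition}

\subsection{Auxiliary lemmas}
Let $\varphi\colon X\to\R^n$ be continuous, and let $y\notin\varphi(X)$. Denote by $w_i(\varphi,y)$ the Brouwer degree at $y$ of a continuous extension of $\varphi|_{C_i}$ to $\overline{D_i}$, where $D_i$ is oriented as a subset of $\Sp^n$. It depends only on the homotopy class of the map $\varphi-y\colon C_i\to\R^n\setminus\{0\}$.

\begin{lemma}\label{L:Deg}
{\rm(a)} Only finitely many of the numbers $w_i(\varphi,y)$ are non-zero, and their sum is $0$.

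{\rm(b)} Let $f$ be a homeomorphism of $X$ with $fC_i=C_{\pi(i)}$. There is a sign $e(f)=\pm1$ such that $w_i(\varphi\circ f,y)=e(f)\,w_{\pi(i)}(\varphi,y)$ for all $i$, $\varphi$, and $y$.
\end{lemma}

\begin{proof}
(a) Extend $\varphi$ to a continuous map $\Sp^n\to\R^n$. The preimage of $y$ is a compact subset of $\bigcup D_i$, so it meets only finitely many $D_i$. The sum is the degree of a non-surjective map $\Sp^n\to\R^n\cup\{\infty\}$, and hence is $0$.

(b) For $i\ne j$, let $\varphi_{ij}$ be an orientation preserving M\"obius map $\Sp^n\to\R^n\cup\{\infty\}$ with its zero in $D_i$ and its pole in $D_j$. At $y=0$ it has $w_i=1$, and $w_l=0$ for $l\ne i,j$. So $w_j=-1$ by (a).

By Lemma~\ref{L:Top}(a) and Alexander duality, $\check H^{n-1}(C_i)\cong\Z$. The number $w_i(\varphi,y)$ is the image of the class of $(\varphi-y)/|\varphi-y|$ under the coboundary map $\check H^{n-1}(C_i)\to H^n_c(D_i)=\Z$. The map $\varphi_{ij}$ shows that this homomorphism is onto, so it is an isomorphism. Hence the formula in (b) holds with a sign $e_i$ that depends only on $f$ and $i$. Part (a), applied to $\varphi_{\pi(i)\pi(j)}\circ f$, gives $e_i=e_j$.
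\end{proof}

Identify $\Sp^n$ with $\R^n\cup\{\infty\}$ so that $0\in D_0$ and $\infty\in D_1$. Put $\psi_0(x)=x/|x|$ for $x\in X$. Then $w_0(\psi_0,0)=1$.

\begin{lemma}\label{L:Flat}
For each $j\ne0$ there is a continuous map $\psi\colon X\to\Sp^{n-1}$ such that $\psi=\psi_0$ on $C_0$, and $\diam\psi(C_i)\le1/2$ for all $i\ne0,j$.
\end{lemma}

\begin{proof}
Since $\Sp^n\setminus\overline{D_0}$ is a domain, there is a homeomorphism $h$ of $\Sp^n$ that is the identity on $\overline{D_0}$ and sends a point of $D_j$ to $\infty$. Let $\psi_1=h/|h|$ on $X$. Then $\psi_1=\psi_0$ on $C_0$. The set $F$ of indices $l\ne0,j$ with $\diam\psi_1(C_l)>1/2$ is finite.

For $l\in F$, the complement of $h(\overline{D_l})$ is connected and contains $0$ and $\infty$. So there is a path $\gamma$ in $\R^n\setminus h(\overline{D_l})$ from $0$ to a point as distant as we please. The maps $(h-\gamma(t))/|h-\gamma(t)|$ deform $\psi_1$, on a neighborhood of $C_l$, to a map into a hemisphere. Thus there are compact neighborhoods $N_l\subset X$ of the sets $C_l$, $l\in F$, disjoint from each other and from $C_0$, and homotopies $H_l\colon N_l\times[0,1]\to\Sp^{n-1}$ from $\psi_1$ to a constant.

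Choose $\rho>0$ so that each $H_l(\cdot,t)$ maps sets of diameter less than $\rho$ to sets of diameter at most $1/2$. Then choose open sets $U_l\subset X$, with $C_l\subset U_l\subset N_l$, that meet no other peripheral set of diameter at least $\rho$.

The peripheral sets are disjoint and their diameters tend to $0$. So they and the remaining points form an upper semicontinuous decomposition of $X$, and the quotient is a compact Hausdorff space. Urysohn's lemma in this quotient gives continuous functions $\tau_l\colon X\to[0,1]$ that are constant on every peripheral set, equal $1$ on $C_l$, and vanish outside $U_l$.

Define $\psi(x)=H_l(x,\tau_l(x))$ on $N_l$, $l\in F$, and $\psi=\psi_1$ elsewhere. This map is continuous and equals $\psi_0$ on $C_0$. Let $i\ne0,j$. If all $\tau_l$ vanish on $C_i$, then $i\notin F$ and $\psi=\psi_1$ on $C_i$. Otherwise $C_i\subset U_l$ for some $l$, and $\psi=H_l(\cdot,t)$ on $C_i$ for a single $t$. In this case either $i=l$ and $\psi$ is constant on $C_i$, or $\diam C_i<\rho$. In every case $\diam\psi(C_i)\le1/2$.
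\end{proof}

\subsection{Proof of Proposition~\ref{P:Newman}}
Choose $\epsilon$ so that $|\psi_0(x)-\psi_0(x')|\le1/2$ whenever $x,x'\in C_0$ and $d(x,x')<\epsilon$. For $g\in A$, the maps $\psi_0\circ g$ and $\psi_0$ are then homotopic on $C_0$. Hence $e(g)=1$.

Suppose that $A$ is non-trivial. The stabilizer in $A$ of a peripheral set is closed and has finite index, so it is open. These stabilizers have trivial intersection by Lemma~\ref{L:Top}(c), so $A$ is profinite. After replacing $A$ by a non-trivial Sylow subgroup, we may assume that it is a pro-$p$ group for some prime $p$. Then each peripheral set is either invariant under $A$ or has an orbit whose size is divisible by $p$. Some $C_j$ is not invariant. Let $\psi$ be the map given by Lemma~\ref{L:Flat} for this $j$.

Choose a Lipschitz map $\tilde\psi\colon X\to\R^n$ with $|\tilde\psi-\psi|\le1/4$, and average it with respect to the Haar probability measure:
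$$
\varphi(x)=\int_A\tilde\psi(gx)\,dg.
$$
The map $\varphi$ is continuous and $A$-invariant. If the elements of $A$ are $\eta$-quasisymmetric, then Minkowski's inequality and Lemma~\ref{L:Inv} give $\|\varphi_k\|_\lambda\le\|\tilde\psi_k\|_{\eta(2\lambda)}<\infty$ for each component. By Lemma~\ref{L:Null}, there is $y\notin\varphi(X)$ with $|y|<1/4$.

Let $C_i$ be invariant, so that $i\ne j$. For $x\in C_i$ and $g\in A$ we have $|\psi(gx)-\psi(x)|\le1/2$. This holds by the choice of $\epsilon$ if $i=0$, and by Lemma~\ref{L:Flat} otherwise. Therefore
$$
|\varphi(x)-y-\psi(x)|<1=|\psi(x)|\quad\text{on }C_i,
$$
and so $w_i(\varphi,y)=w_i(\psi,0)$. This number is $1$ for $i=0$. It is $0$ for the other invariant $C_i$, because then $\psi(C_i)$ lies in a ball that does not contain $0$.

By Lemma~\ref{L:Deg}(b) and the invariance of $\varphi$, the numbers $w_i(\varphi,y)$ are constant on $A$-orbits. So the non-invariant peripheral sets contribute a multiple of $p$ to their sum. Hence $\sum_iw_i(\varphi,y)\equiv1\pmod p$, which contradicts Lemma~\ref{L:Deg}(a).
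\qed

\section{Proofs of Theorems~\ref{T:Klein}, \ref{T:Main}, \ref{T:Var}, and~\ref{T:Pattern}}\label{S:Proofs}

\begin{proof}[Proof of Theorem~\ref{T:Main}]
Let $K$ be the compact group from Proposition~\ref{P:Unif}, and let $K_s$ be the subgroup that preserves each of $C_0,\dots,C_s$. These subgroups are closed, decrease with $s$, and have trivial intersection. By compactness, for large $s$ the elements of $K_s$ move all points by less than $\epsilon$. Proposition~\ref{P:Newman} shows that $K_s$ is trivial. It has finite index in $K$ by Lemma~\ref{L:NoWand}, so $K$ is finite. By Proposition~\ref{P:Unif}, $Q$ is a finite union of double cosets $GfK$. Thus $[Q:G]<\infty$, and $G$ is rigid by (H1).

A finitely generated group $G'$ quasi-isometric to $G$ is hyperbolic, and $\partial G'$ is quasisymmetric to $X$. So $G'$ satisfies the same hypotheses, and it maps with finite kernel onto a finite index subgroup of $\QS(\partial G')\cong Q$. The intersection of this subgroup with $G$ has finite index in both.
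\end{proof}

\begin{corollary}\label{C:Unique}
Under the hypotheses of Theorem~\ref{T:Main}, a quasisymmetric self-map of $\partial G$ that is the identity on one peripheral set is the identity.
\end{corollary}

\begin{proof}
Let $A$ be the group of all elements of $Q$ that fix this peripheral set pointwise. By (H2), $A\cap G$ is finite. Since $[Q:G]<\infty$, the group $A$ is finite, and Proposition~\ref{P:Newman} applies to it.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:Klein}]
The limit set, with the spherical metric, is quasisymmetric to $\partial G$. It is Ahlfors regular of dimension equal to the critical exponent of $G$~\cite{Su79}. By invariance of domain, it is not all of $\Sp^n$. The limit set of a convex cocompact group is either the whole sphere or has Hausdorff dimension less than $n$~\cite{Tu84}. So Theorem~\ref{T:Main} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:Var}]
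We recall why $\partial\pi_1(M)$ is a Sierpi\'nski set; cf.~\cite{La09}. The double of $M$ has a negatively curved $\mathcal C^2$ metric. Its universal cover has ideal boundary $\Sp^n$ and contains $\widetilde M$ as a convex subset. Each component of $\partial\widetilde M$ is a complete totally geodesic hypersurface, and its limit sphere divides $\Sp^n$ into two balls, which appear as hemispheres from a point of the hypersurface. Let $D_i$ be the open ball on the side away from $\widetilde M$.

These hypersurfaces form a locally finite family, and their mutual distances are bounded below. So $\diam D_i\to0$, and the closures $\overline{D_i}$ are disjoint. The complement of $\bigcup D_i$ is the limit set of $\pi_1(M)$. It is nowhere dense, being a limit set other than the whole sphere. Thus it is a Sierpi\'nski set, and Theorem~\ref{T:Main} applies.

If the curvature is at most $-1$, then $\widetilde M$ is CAT$(-1)$, and $e^{-(x|y)}$ is a visual metric on its boundary~\cite{Bd95}. This metric is Ahlfors regular of dimension equal to the volume entropy~\cite{Co93}.
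\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:Pattern}]
Let $\Gamma=\pi_1(N)$, and let $P$ be the group of quasisymmetric maps of $\partial\widetilde N$ that permute the limit spheres of the lifts of $\Sigma$. The lifts cut $\widetilde N$ into convex tiles, whose adjacency graph is a tree. The ideal boundary $\Lambda_Y$ of a tile $Y$ is the boundary of its stabilizer $\Gamma_Y$. As in the previous proof, it is a Sierpi\'nski set whose peripheral sets are the limit spheres of the lifts that bound $Y$.

The tiles correspond to the maximal families of limit spheres no two of which are separated by a third limit sphere. The set $\Lambda_Y$ is the closure of the union of the corresponding family. So $P$ acts on the tree and permutes the sets $\Lambda_Y$ accordingly.

Let $P_Y$ be the stabilizer of $Y$. Suppose that $f\in P_Y$ is the identity on $\Lambda_Y$. Then $f$ preserves each adjacent tile $Y'$, and it is the identity on a peripheral set of $\Lambda_{Y'}$. By Corollary~\ref{C:Unique}, it is the identity on $\Lambda_{Y'}$. By induction, $f$ is the identity on the ideal boundaries of all tiles, and their union is dense. Thus $P_Y$ embeds in $\QS(\Lambda_Y)$, and Theorem~\ref{T:Var} gives $[P_Y:\Gamma_Y]<\infty$ for every $Y$. Since $\Gamma$ has finitely many orbits of tiles, $[P:\Gamma]<\infty$.
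\end{proof}

\section{An example}\label{S:Ex}

\noindent
The manifolds of M.~Gromov and W.~Thurston~\cite{GT87} show that, for each $n\ge3$, the results above apply to groups outside the scope of Theorem~\ref{T:Fr} and of pattern rigidity for lattices.

\begin{proposition}\label{P:Ex}
For each $n\ge3$ there is a compact negatively curved $(n+1)$-manifold $M$ with totally geodesic boundary that has the following properties.

{\rm(a)} The group $G=\pi_1(M)$ is a convex cocompact subgroup of $\Isom(\Hy^{n+1})$ whose limit set is homeomorphic to a Sierpi\'nski set in $\Sp^n$. In particular, $G$ is rigid.

{\rm(b)} The double $N$ of $M$ is not homotopy equivalent to a hyperbolic manifold, and Theorem~\ref{T:Pattern} applies to $N$ and $\Sigma=\partial M$.

{\rm(c)} The group $G$ is not quasi-isometric to the fundamental group of any compact hyperbolic $(n+1)$-manifold with non-empty totally geodesic boundary.
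\end{proposition}

\begin{proof}
We use the construction of~\cite{GT87} in the form given in~\cite[Section~2]{Ka07}; see also~\cite{MST23}. It starts from a closed hyperbolic $(n+1)$-manifold with an isometric action of a dihedral group of order $2m$. A fundamental domain $O$ is bounded by two totally geodesic hypersurfaces that meet at the angle $\pi/m$. Gluing $2(m-1)$ copies of $O$ cyclically, by reflections, gives a closed manifold $N$ with a singular hyperbolic metric. For suitable choices, $N$ is not homotopy equivalent to a hyperbolic manifold. Moreover, its metric can be changed in a tube about the singular locus, in a rotationally symmetric way, to a smooth negatively curved metric. The new metric is invariant under the reflections of $N$.

Let $M$ be the union of $m-1$ consecutive copies of $O$. Then $N$ is the double of $M$, and $\partial M$ is the fixed set of a reflection. So $\partial M$ is totally geodesic in the smooth metric, and $\partial G$ is a Sierpi\'nski set. In the original metric, $M$ is hyperbolic, and its boundary is totally geodesic except for a corner of angle $(m-1)\pi/m<\pi$. Thus $M$ is locally convex, and the developing map embeds $\widetilde M$ as a convex subset of $\Hy^{n+1}$. Hence $G$ is convex cocompact. As in the proof of Theorem~\ref{T:Klein}, $\partial G$ has conformal dimension less than $n$. This proves (a) and (b).

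Suppose that (c) fails. The group $G$ is torsion-free, so by Theorem~\ref{T:Fr} it is isomorphic to $\pi_1(M')$ for a compact hyperbolic $(n+1)$-manifold $M'$ with totally geodesic boundary. For both $M$ and $M'$, the conjugates of the fundamental groups of the boundary components are exactly the stabilizers of the peripheral sets. By Lemma~\ref{L:Top}(c), the isomorphism matches these subgroups. Hence the doubles of $M$ and $M'$ have isomorphic fundamental groups. Both doubles are aspherical and the second is hyperbolic, which contradicts (b).
\end{proof}

\begin{thebibliography}{MSW11}

\bibitem[Bi12]{Bi12} K.~Biswas, \emph{Flows, fixed points and rigidity for Kleinian groups}, Geom. Funct. Anal. 22 (2012); arXiv:0903.2419.

\bibitem[Bo11]{Bo11} M.~Bonk, \emph{Uniformization of Sierpi\'nski carpets in the plane}, Invent. Math. 186 (2011).

\bibitem[BKM09]{BKM09} M.~Bonk, B.~Kleiner, S.~Merenkov, \emph{Rigidity of Schottky sets}, Amer. J. Math. 131 (2009).

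\bibitem[BM13]{BM13} M.~Bonk, S.~Merenkov, \emph{Quasisymmetric rigidity of square Sierpi\'nski carpets}, Ann. of Math. 177 (2013).

\bibitem[Bd95]{Bd95} M.~Bourdon, \emph{Structure conforme au bord et flot g\'eod\'esique d'un CAT$(-1)$-espace}, Enseign. Math. 41 (1995).

\bibitem[BP03]{BP03} M.~Bourdon, H.~Pajot, \emph{Cohomologie $\ell_p$ et espaces de Besov}, J. Reine Angew. Math. 558 (2003).

\bibitem[Bw99]{Bw99} B.~Bowditch, \emph{Convergence groups and configuration spaces}, in Geometric Group Theory Down Under, de Gruyter, 1999.

\bibitem[Co93]{Co93} M.~Coornaert, \emph{Mesures de Patterson--Sullivan sur le bord d'un espace hyperbolique au sens de Gromov}, Pacific J. Math. 159 (1993).

\bibitem[Dr69]{Dr69} A.~Dress, \emph{Newman's theorems on transformation groups}, Topology 8 (1969).

\bibitem[Fr06]{Fr06} R.~Frigerio, \emph{Commensurability of hyperbolic manifolds with geodesic boundary}, Geom. Dedicata 118 (2006); arXiv:math/0502209.

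\bibitem[GT87]{GT87} M.~Gromov, W.~Thurston, \emph{Pinching constants for hyperbolic manifolds}, Invent. Math. 89 (1987).

\bibitem[Ha15]{Ha15} P.~Ha\"issinsky, \emph{Hyperbolic groups with planar boundaries}, Invent. Math. 201 (2015).

\bibitem[HL26]{HL26} P.~Ha\"issinsky, Y.~Luo, \emph{Quasisymmetric universality, quasi-isometric classification and topological rigidity of Kleinian groups}, arXiv:2608.12287.

\bibitem[Ka07]{Ka07} M.~Kapovich, \emph{Convex projective structures on Gromov--Thurston manifolds}, Geom. Topol. 11 (2007); arXiv:math/0604231.

\bibitem[KK00]{KK00} M.~Kapovich, B.~Kleiner, \emph{Hyperbolic groups with low-dimensional boundary}, Ann. Sci. \'Ecole Norm. Sup. 33 (2000).

\bibitem[La06]{La06} J.-F.~Lafont, \emph{Strong Jordan separation and applications to rigidity}, J. London Math. Soc. 73 (2006); arXiv:math/0410476.

\bibitem[La09]{La09} J.-F.~Lafont, \emph{A boundary version of Cartan--Hadamard and applications to rigidity}, J. Topol. Anal. 1 (2009).

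\bibitem[Ma99]{Ma99} G.~Martin, \emph{The Hilbert--Smith conjecture for quasiconformal actions}, Electron. Res. Announc. Amer. Math. Soc. 5 (1999).

\bibitem[Me21]{Me21} S.~Merenkov, \emph{No bounded geometry wandering domains for sufficiently regular automorphisms}, arXiv:2105.08760.

\bibitem[Mj12]{Mj12} M.~Mj, \emph{Pattern rigidity and the Hilbert--Smith conjecture}, Geom. Topol. 16 (2012); arXiv:0906.4243.

\bibitem[MST23]{MST23} D.~Monclair, J.-M.~Schlenker, N.~Tholozan, \emph{Gromov--Thurston manifolds and anti-de Sitter geometry}, arXiv:2310.12003.

\bibitem[MSW11]{MSW11} L.~Mosher, M.~Sageev, K.~Whyte, \emph{Quasi-actions on trees II: Finite depth Bass--Serre trees}, Mem. Amer. Math. Soc. 214 (2011).

\bibitem[Ne31]{Ne31} M.~H.~A.~Newman, \emph{A theorem on periodic transformations of spaces}, Quart. J. Math. 2 (1931).

\bibitem[Nt20]{Nt20} D.~Ntalampekos, \emph{Potential Theory on Sierpi\'nski Carpets}, Lecture Notes in Math. 2268, Springer, 2020.

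\bibitem[Op26]{Op26} OpenAI, \emph{The Hilbert--Smith conjecture in every finite dimension}, preprint, 2026, \texttt{github.com/openai/math}.

\bibitem[Pa96]{Pa96} F.~Paulin, \emph{Un groupe hyperbolique est d\'etermin\'e par son bord}, J. London Math. Soc. 54 (1996).

\bibitem[RS97]{RS97} D.~Repov\v s, E.~\v S\v cepin, \emph{A proof of the Hilbert--Smith conjecture for actions by Lipschitz maps}, Math. Ann. 308 (1997).

\bibitem[Sch95]{Sch95} O.~Schramm, \emph{Transboundary extremal length}, J. Anal. Math. 66 (1995).

\bibitem[Sc95]{Sc95} R.~Schwartz, \emph{The quasi-isometry classification of rank one lattices}, Publ. Math. IH\'ES 82 (1995).

\bibitem[Sc97]{Sc97} R.~Schwartz, \emph{Symmetric patterns of geodesics and automorphisms of surface groups}, Invent. Math. 128 (1997).

\bibitem[Su79]{Su79} D.~Sullivan, \emph{The density at infinity of a discrete group of hyperbolic motions}, Publ. Math. IH\'ES 50 (1979).

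\bibitem[Tu84]{Tu84} P.~Tukia, \emph{The Hausdorff dimension of the limit set of a geometrically finite Kleinian group}, Acta Math. 152 (1984).

\bibitem[Va85]{Va85} J.~V\"ais\"al\"a, \emph{Quasim\"obius maps}, J. Anal. Math. 44 (1984/85).

\end{thebibliography}

\end{document}
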